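# Rank rigidity for CAT(0) spaces with the duality condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let X be a proper, geodesically complete, finite-dimensional CAT(0) space. We prove that a group of isometries with unbounded orbits that acts minimally on ∂X contains a rank one isometry, unless X is Euclidean. With a theorem of Stadler, this proves rank rigidity for every group satisfying the Chen–Eberlein duality condition. We assume no smooth or polyhedral structure, no periodic flat, and no restriction on the dimension of flats.

## 1. Introduction

Fernós [F] identifies Poisson boundaries and proves a Tits alternative for groups acting on CAT(0) cube complexes. Both results rest on the contracting behaviour provided by the rank rigidity theory of Caprace and Sageev [CS]. For general CAT(0) spaces, the corresponding input is the Rank Rigidity Conjecture of Ballmann and Ballmann–Buyalo [B95, BBu]. It predicts that a sufficiently large group contains a rank one isometry unless the space is a product, a symmetric space or a Euclidean building.

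Throughout, **X is a proper, geodesically complete CAT(0) space of finite topological dimension N ≥ 1**, and Γ is a group of isometries of X. Finite dimension is automatic when X is cocompact [LN]. The boundary ∂X carries the cone topology.

An isometry has *rank one* if it has an axis that bounds no flat half-plane. Points ξ, η ∈ ∂X are *dual* if γₙo → ξ and γₙ⁻¹o → η for some γₙ ∈ Γ and o ∈ X. The *duality condition* says that the two endpoints of every geodesic line are dual. It is the metric substitute for Poincaré recurrence of the geodesic flow.

### Previous results

- For Hadamard manifolds, rank rigidity is due to Ballmann [B85] and Burns–Spatzier [BS]. Eberlein–Heber [EH] proved it assuming only the duality condition.
- For singular spaces, there are theorems for polyhedra of dimension two and Euclidean polyhedra of dimension three (Ballmann–Brin [BB]), and for cube complexes [CS].
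- Stadler proved the conjecture for geometric actions on spaces without 3-flats [S2], following work of Ricks [R]. He also proved rigidity for geometric actions when every line lies in an n-flat, n ≥ 2, and some periodic n-flat bounds no flat half-space [S1].
- Under the duality condition, Ontaneda–Ricks [OR] showed that generic lines have flat parallel sets. Stadler's theorem on symmetric subsets of ∂X [S3], stated in §7, handles the actions that are not minimal on ∂X.

This leaves the minimal actions, which we treat here.

### New results

**Theorem A.** *If Γ has unbounded orbits and acts minimally on ∂X, then Γ contains a rank one isometry or X is a Euclidean space.*

**Theorem B (rank rigidity).** *If Γ satisfies the duality condition, then at least one of the following holds:*

1. *Γ contains a rank one isometry.*
2. *X is a nontrivial metric product.*
3. *X is a Riemannian symmetric space or a Euclidean building, of rank at least 2.*

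Theorem B extends the Eberlein–Heber theorem to singular spaces. The group need not be discrete or cocompact. For the questions studied in [F] it gives the following.

**Corollary C.** *Let Γ act properly and satisfy the duality condition. Suppose X is not a line and is not as in (2) or (3). Then Γ contains a nonabelian free group and is acylindrically hyperbolic. For every generating measure of finite entropy, the Poisson boundary is the Gromov boundary of the curtain model of X with its hitting measure.*

We do not prove that every geometric action satisfies the duality condition. Theorem B reduces the conjecture for geometric actions on geodesically complete spaces to that recurrence statement.

### Method

If Γ is minimal and has no rank one element, we construct a closed, rotation-invariant family of k-flats, k ≥ 2, containing every line. We then distinguish two cases.

- If geodesics branch robustly, a generic flat branches along hyperplanes in a dense set of directions. These hyperplanes produce reflections that spread singular lines to every direction, which is a contradiction (§§4–5).
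- Otherwise X is a manifold outside a set of codimension two. A mod 2 degree argument then replaces unique extension of geodesics in the continuity method of [EH], and X turns out to be Euclidean (§6).

## 2. Preliminaries

A *k-flat* is an isometric embedding F: ℝᵏ → X, which we also identify with its image. A *line* is a 1-flat. Convergence is locally uniform, so flats Fₙ with Fₙ(0) bounded subconverge. We write F[u] ∈ ∂X for the endpoint of t ↦ F(tu). The union P(F) of the flats parallel to F is closed and convex, and splits as ℝᵏ × Y.

We write ∠ for the Tits angle and b_ξ for a Busemann function. The point at distance t from x on the ray [x, ξ) is φ_t(x) = φ_t^ξ(x). We use the following standard facts [BH, II.2, II.8, II.9].

**(C1)** The map φ_t is proper, surjective and 1-Lipschitz. If c is a line and ξₙ → c(∞), there are lines cₙ → c with cₙ(∞) = ξₙ. (Extend the rays [c(−Tₙ), ξₙ), where Tₙ → ∞ slowly.)

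**(C2)** Along a ray to ξ, the function b_η is convex and its slope tends to −cos∠(ξ, η).

**(C3)** If b_η is affine on a line c, then η ∈ ∂P(c). Indeed, either η is an endpoint of c, or the rays from c to η sweep out a flat half-plane [BH, II.9.3].

**(C4)** In any complete CAT(0) space, if the distance to a closed convex set C′ is constant on a convex set C, then the projection C → C′ is an isometric embedding.

For ξ ∈ ∂X put

d_ξ(x, x′) = lim_{t→∞} d(φ_t x, φ_t x′),

and let X^ξ be the completed metric quotient of (X, d_ξ); compare [Le]. This space is CAT(0). Indeed, the four-point condition passes to the limit. Approximate midpoints of x and x′ are given by points m_t such that φ_t(m_t) is the midpoint of φ_t x and φ_t x′. For every line c ending at ξ, the set P(c) embeds isometrically in X^ξ.

**Lemma 2.1.** *If E is a 2-flat, then P(E(ℝu)) = P(E) for all but countably many unit vectors u.*

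*Proof.* Suppose not. By separability there are points xₙ ∈ P(E(ℝuₙ)) and x ∈ P(E(ℝu)) ∖ P(E) with xₙ → x, uₙ → u and uₙ ≠ u. Let ℓₙ and ℓ be the corresponding parallel lines, with ℓₙ(0) = xₙ and ℓ(0) = x. Choose a unit vector v ⊥ u, and put b_± = b_{E[±v]} and φ = φ^{E[v]}.

Fix s > 0. Set tₙ = s/⟨uₙ, v⟩ and zₙ = ℓₙ(tₙ). By convexity,

d(zₙ, ℓ(tₙ)) ≤ d(xₙ, x) + |tₙ||uₙ − u| = s + o(1).

Also b_±(zₙ) = b_±(xₙ) ∓ s, while b_± are constant on every line parallel to ℓ. So from ℓ(tₙ) to zₙ the function b₊ drops by s + o(1), over a distance at most s + o(1). The CAT(0) midpoint inequality gives d(zₙ, φ_s ℓ(tₙ)) → 0.

The line φ_s∘ℓ is parallel to ℓ, so

b₋(φ_s x) = lim b₋(zₙ) = b₋(x) + s.

This holds for all s. Hence the rays from x to E[v] and E[−v] form a line. That line lies in the product P(ℓ), so x ∈ P(E), a contradiction. ∎

## 3. A family of flats

In §§3–6 we assume the hypotheses of Theorem A. The set of dual pairs is nonempty, closed and invariant under Γ × Γ. By minimality, **any two points of ∂X are dual**.

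Call a ray r *universal* if for every line c there are γₙ ∈ Γ and tₙ → ∞ with γₙr(tₙ + ·) → c. The next statement is a variant of the main theorem of [OR].

**Proposition 3.1.** *Universal rays exist. There is k ≥ 1 such that every line lies in a k-flat, and X^ξ ≅ ℝᵏ whenever ξ is the endpoint of a universal ray.*

*Proof.* Fix a line c and T, ε > 0. Consider the condition that for some γ ∈ Γ and t > T, the map γr(t + ·) is ε-close to c on [−T, T]. It is open in r, and countably many such conditions define universality.

The condition is dense among the rays from any given point x. Given ξ, choose gₙ with gₙo → ξ and gₙ⁻¹o → c(−∞), and extend [x, gₙc(T)] to a ray. These rays converge to [x, ξ). They eventually satisfy the condition, because [gₙ⁻¹x, c(T)] converges to c((−∞, T]). By Baire's theorem there is ξ₀ such that [x, ξ₀) is universal for all x in a countable dense set D ⊂ X.

If [x, ξ) is universal and c is any line, a limit of the maps γₙ∘φ_{tₙ} induces an isometric embedding

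X^ξ → P(c), with φ_t x ↦ c(t).  (1)

Put Z = X^{ξ₀}. By (1), Z is proper. An isometric self-embedding of a proper space that fixes a point is onto.

For x, x′ ∈ D, apply (1) to lines through these points ending at ξ₀. This gives pointed embeddings (Z, x) → (Z, x′) and back, which must be isometries. By Arzelà–Ascoli, Z is homogeneous. Now fix a line c with c(0) = x ∈ D and c(∞) = ξ₀. The same argument shows that P(c) = Z. It also shows that P(c′) = P(c) for every line c′ through x with P(c′) ⊂ P(c).

Write Z = ℝᵏ × Z′, where ℝᵏ is the maximal Euclidean factor [BH, II.6.15]. The line c is parallel to this factor. Suppose Z′ is not a point. It is homogeneous, hence unbounded, so it contains a line through each of its points. Such a line and c span a 2-flat E through x. By Lemma 2.1, some line c′ ⊂ E through x has P(c′) = P(E) ⊂ P(c). Thus P(E) = Z, and Z′ has a Euclidean factor, a contradiction.

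So Z = P(c) = ℝᵏ. By (1), every line lies in a k-flat. If ξ is the endpoint of a universal ray, then X^ξ both embeds in ℝᵏ and contains a copy of ℝᵏ. ∎

If k = 1, some line c satisfies P(c) = c. Its endpoints are dual, so Γ contains a rank one isometry by [B95, Lemmas III.3.1 and III.3.2]. **From now on k ≥ 2, and we must show that X is Euclidean.**

Call ξ *regular* if X^ξ ≅ ℝᵏ, and let q_ξ: X → ℝᵏ be the 1-Lipschitz quotient map. For every line c ending at a regular point ξ, the set P(c) is the unique k-flat containing c, and q_ξ maps it isometrically onto ℝᵏ. Call these flats, with any parametrization, *regular*. They are exactly the k-flats with a regular boundary point, and they satisfy P(F) = F.

Let 𝓕 be the closure of the set of regular flats. It is a Polish space, invariant under Γ and under reparametrization by Isom(ℝᵏ).

We will use the following consequence of universality. Suppose F₀, F ∈ 𝓕, the ray F₀(ℝ₊u) is universal, and P(F(ℝu′)) = F. Then there are γₙ ∈ Γ, tₙ → ∞ and ρ ∈ O(k) with

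γₙF₀(tₙu + ·) → F∘ρ and ρu = u′.  (2)

**Lemma 3.2.** *For each unit vector u, the flats F for which F(ℝ₊u) is universal form a dense G_δ subset of 𝓕.*

*Proof.* Only density needs proof. Let F be a flat with F[u₀] regular. Apply Lemma 2.1 to the planes containing u₀. It shows that P(F(ℝw)) = F for a dense set of directions w. After a small rotation of the parametrization we may assume P(F(ℝu)) = F. Now apply (2) with u′ = u and compose with ρ⁻¹. ∎

## 4. Transport of singular lines

**Lemma 4.1.** *Let H ∈ 𝓕, let u ⊥ v be unit vectors, and let c be any line ending at ξ = H[u]. Then some H′ ∈ 𝓕 contains c, together with a ray from c(0) that is asymptotic in X^ξ to the ray s ↦ H(sv).*

*Proof.* Normalize Busemann functions to vanish at H(0), and put β_x(w) = |w| b_{H[w]}(x). By the CAT(0) inequality, y ↦ d(x, H(y))² − |y|² is convex on ℝᵏ. Its recession function is 2β_x, so β_x is sublinear. Every 1-Lipschitz map q: X → ℝᵏ with q∘H = id satisfies

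⟨q(x), w⟩ ≥ −β_x(w) for all x and w.  (3)

*Step 1.* We claim that for every w ≠ 0 and every line c′ ending at H[w], there are H′ ∈ 𝓕 containing c′ and a 1-Lipschitz map q with

q∘H = q∘H′ = id and ⟨q(x), w⟩ = −β_x(w) for all x.

If H[w] is regular, take q = q_{H[w]} and H′ = P(c′). For |w| = 1 we then have q∘φ_t = q + tw, which gives the inequality opposite to (3). The general case follows by taking limits, using Lemma 3.2 and (C1).

*Step 2.* Write x_t = φ_t^ξ(x). By (C2), the sublinear functions

g_t(w) = β_{x_t}(w) + t⟨u, w⟩

are nonincreasing in t. They are bounded below by −|w| d(x, H(0)). Their limit g is sublinear, g ≤ β_x, and

g(−u) ≤ lim (d(x_t, H(0)) − t) = −β_x(u).

Put h(x) = g(v) = lim b_{H[v]}(x_t). For δ > 0,

β_x(u + δv) ≥ g(u + δv) ≥ g(δv) − g(−u) ≥ δh(x) + β_x(u).  (4)

The function h is φ_t-invariant and 1-Lipschitz for d_ξ. It is convex on X^ξ, as one sees by applying the convexity of b_{H[v]} to the approximate midpoints of §2.

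*Step 3.* Apply Step 1 to w = u + δv and to lines c_δ → c ending at H[u + δv]. This gives q_δ and H′_δ. By (3) and (4),

δ⟨q_δ(x), v⟩ = −β_x(u + δv) − ⟨q_δ(x), u⟩ ≤ −δh(x).

Let q and H′ be subsequential limits as δ → 0. Then c ⊂ H′, q∘H = q∘H′ = id, ⟨q, u⟩ = −b_ξ and ⟨q, v⟩ ≤ −h.

Since q is 1-Lipschitz, it follows that q(x_t) = q(x) + tu. Applying (3) at x_t gives ⟨q, v⟩ ≥ −h. Hence h = −⟨q, v⟩.

So h decreases at unit speed along both rays s ↦ H(sv) and s ↦ H′(q(c(0)) + sv). In X^ξ, each ray consists of the projections of its initial point to the convex sublevel sets of h. Projections are 1-Lipschitz, so the rays are asymptotic. ∎

Fix R, ε > 0. For E ∈ 𝓕, call an affine line L ⊂ ℝᵏ *(R, ε)-singular for E* if some H ∈ 𝓕 contains E(L) and a point x with

d(x, E(L)) ≤ R and d(x, E) ≥ ε.

Sliding x parallel to E(L) changes neither distance. Hence the set of such lines L is closed.

**Lemma 4.2.** *Let E, E′ be regular flats with E[u] = E′[u] = ξ. Suppose that for some D ≥ 0,*

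*d_ξ(E(y), E′(y′))² = D² + |y − y′|² for all y, y′.*

*Then a line L parallel to u is (R, ε)-singular for E if and only if it is so for E′.*

*Proof.* By symmetry it suffices to prove one implication. Let L = y₀ + ℝu be singular for E, with witnesses H and x. We may assume that x = r(s), where s ≤ R and r is a ray in H from E(y₀) orthogonal to E(L). Lemma 4.1 gives H′ ∈ 𝓕 containing E′(L), and a ray r′ ⊂ H′ from E′(y₀) that is asymptotic to r in X^ξ.

We work in X^ξ, which contains C = P(E(L)) and C′ = P(E′(L)) as closed convex subsets. The convex function ψ = d(·, C′) is bounded on E. We claim that every point of E minimizes ψ on C.

Let C₁ ⊂ C be a nonempty sublevel set of ψ. The function ψ is nonincreasing on every ray with endpoint in ∂E, so ∂E ⊂ ∂C₁. Hence d(·, C₁) is nonincreasing on every ray of E, and is therefore constant on E. By (C4), C₁ contains a flat parallel to E. Since P(E) = E, we get E ⊂ C₁. This proves the claim.

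The function ψ is also bounded, hence nonincreasing, on r. So E ∪ r lies in the minimum set of ψ on C. By (C4), the projection to C′ is isometric on this set.

The projection sends E to a flat parallel to E′, hence to E′. By the hypothesis on d_ξ it sends E(y₀) to E′(y₀), and therefore r to r′. Thus d(r′(s), E′) = d(r(s), E) ≥ ε, and H′ and r′(s) are the required witnesses. ∎

## 5. Robust branching is impossible

Let Σ_x be the space of directions and T_x the tangent cone at x. We use the following facts from [LN, §5].

**(L1)** The space Σ_x is compact, its geodesics extend to length π, and each direction is tangent to a geodesic of X. The map log_x: X → T_x is onto, is 1-Lipschitz, and preserves distance from x. It changes distances within B(x, r) by o(r) as r → 0.

For directions v, v̄ ∈ Σ_x at angle π, define the *excess*

ex(v, v̄) = max_w (∠(v, w) + ∠(w, v̄)) − π = max{∠(v̄, w) : ∠(v, w) = π}.

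The two expressions agree because geodesics of Σ_x extend. An interior point of a geodesic is a *branch point* if its two directions have positive excess. We say that X *branches robustly* if [y, z] has a branch point for all (y, z) in some nonempty open subset of X × X.

**Lemma 5.1.** *Given x ∈ X and δ > 0, there is r > 0 such that every geodesic through x has excess less than δ at its points in B(x, r) ∖ {x}.*

*Proof.* Suppose the excess is at least δ at a point at distance s from x. Continue beyond that point for length s in two directions making angle at least δ. The two endpoints have the same image under log_x and are at least 2s·sin(δ/2) apart. For small s this contradicts (L1). ∎

**Proposition 5.2.** *X does not branch robustly.*

*Proof.* Suppose that it does. A *wall* of F ∈ 𝓕 with unit normal n is a hyperplane {⟨y, n⟩ = a} such that some F′ ∈ 𝓕, F′ ≠ F, agrees with F on {⟨y, n⟩ ≤ a}.

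Let V range over the closures of a countable base of S^{k−1}, and let j ∈ ℕ. Let 𝓕(V, j) be the set of flats having a wall with n ∈ V, |a| ≤ j and

max_{|y|≤j} d(F(y), F′(y)) ≥ 1/j.

These sets are closed, so their boundaries are nowhere dense. Fix a countable dense set Q ⊂ S^{k−1}. By Lemma 3.2 and Baire's theorem, choose F ∈ 𝓕 such that:

- F(ℝ₊u) is universal for every u ∈ Q;
- F lies in the interior of each 𝓕(V, j) that contains it.

Fix e ∈ Q.

**Step 1: F has a wall.** Let ex(y, w) be the excess of the line F(y + ℝw) at F(y). It is continuous in the unit vector w. It is upper semicontinuous in y, by semicontinuity of angles.

Choose a basis e₁, …, e_{k−1} of e^⊥. For δ > 0, consider the set of y such that ex(y, w) ≥ δ for all unit w ∈ span(e, eᵢ). This set is closed. By Lemma 5.1 it meets each plane parallel to span(e, eᵢ) in a discrete set. By Fubini's theorem, its projection to e^⊥ is null.

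Hence, at every point y of almost every line parallel to e, there are unit vectors wᵢ ∈ span(e, eᵢ) with ex(y, wᵢ) = 0 for all i.

By universality and robust branching, an open set of lines of F parallel to e have branch points. So there is a point y with ex(y, e) > 0 and ex(y, wᵢ) = 0 for all i. For the rest of this step we move the origin to y. Since wᵢ ≠ ±e, the wᵢ span a hyperplane A that does not contain e.

Let q = q_{F[e]}, normalized by q∘F = id. Let 𝓗 be the set of k-flats H that agree with F on ℝ₊e and satisfy q∘H = id. These flats are regular. For H ∈ 𝓗 define

f_H(y) = d(H(y), F(y)) and g_H(y) = lim_{t↓0} f_H(ty)/t.

Then f_H is convex, g_H is sublinear, and 0 ≤ g_H ≤ f_H. If H(y) = F(y) and u is a unit vector, consider the path

t ↦ H(y + tu) for t ≤ 0,  t ↦ F(y + tu) for t ≥ 0.  (5)

It is a line, because q maps it to t ↦ y + tu.

Take y = 0 and u = ±wᵢ in (5). Since ex(0, wᵢ) = 0, we get g_H(±wᵢ) = 0. So every g_H vanishes on A and is invariant under translation by A.

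Since ex(0, e) > 0, the ray F(ℝ₊e) has a backward extension making a positive angle with F(−ℝ₊e). The parallel set of this line gives H₀ ∈ 𝓗 with g_{H₀}(−e) > 0. Let λ be the linear functional with kernel A and λ(−e) = g_{H₀}(−e). Then g_{H₀} = λ on {λ ≥ 0}.

Enumerate Q ∩ {λ < 0} as u₀, u₁, …. Given H_m ∈ 𝓗, form the line (5) with H = H_m, y = 0 and u = u_m. It ends at a regular point, so its parallel set is a k-flat. This flat contains the lines (5) for all y with H_m(y) = F(y). In particular it contains F(ℝ₊e), so we can parametrize it as H_{m+1} ∈ 𝓗. It has two properties:

- H_{m+1} = F on {H_m = F} + ℝ₊u_m;
- H_{m+1} = H_m on −ℝ₊u_m.

By the second property and A-invariance, g_{H_m} = λ on {λ ≥ 0} for every m. Let F′ ∈ 𝓕 be a subsequential limit of the H_m. By the first property F′ = F on {λ ≤ 0}, while d(F′(y), F(y)) ≥ λ(y). So A is a wall.

**Step 2: the normals of walls of F are dense.** By Step 1, F lies in the interior of some 𝓕(V, j), where V can be taken arbitrarily small. Let u ∈ Q and u′ ∈ Q ∩ V. By (2),

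γₙF(tₙu + ρ⁻¹·) → F, with ρu = u′.

These flats eventually have a wall with normal in V. So F has a wall with normal in ρ⁻¹V, which is within diam V of u.

**Step 3: each wall gives a reflection.** We claim that for each wall of F there is a reflection σ of ℝᵏ, with mirror parallel to the wall, having the following property for all R and ε:

(∗) If L is (R, ε)-singular for F and is not parallel to the mirror, then σL is (R, ε)-singular for F.

The reflection is a holonomy around three asymptotic flats, in the spirit of [Le].

Let n and F′ belong to the wall. Write A = n^⊥, ℝᵏ = A × ℝ and P(F|_A) = A × Y. Then F = id × ℓ and F′ = id × ℓ′ for distinct lines ℓ, ℓ′ of Y that agree near −∞. Their forward endpoints η and η′ are distinct.

We first show that η is isolated in the Tits boundary of Y. Otherwise there is ζ ∈ ∂Y with θ = ∠(η, ζ) ∈ (0, π). Choose u ∈ Q with ⟨u, n⟩ > 0. By (2), γₙF(tₙu + ·) → F∘ρ with ρu = u, and we may assume γₙζ → ζ′. By (C2),

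b_{ζ′}(F(ρy)) = −⟨y, n⟩ cos θ + const.

By (C3), ζ′ ∈ ∂P(F(ℝu)) = ∂F. But then b_{ζ′}∘F has gradient of norm 1, contradicting |cos θ| < 1.

Hence Y contains a line ℓ″ from η′ to η [BH, II.9.21]. Put F″ = id × ℓ″. Each of F′ and F″ shares a boundary point F[u], u ∈ Q, with F. So both are regular.

Two lines with a common endpoint ω become parallel in X^ω. So we can parametrize ℓ″ so that, for some D ≥ 0,

lim_{t→∞} d(ℓ(s + t), ℓ″(s′ + t))² = D² + (s − s′)².

Similarly, there is m ∈ ℝ such that a relation of this form holds for ℓ′ and s ↦ ℓ″(2m − s). Define σ(a, s) = (a, 2m − s).

Lemma 4.2 now applies to the following pairs:

- (F, F′), in all directions u with ⟨u, n⟩ < 0;
- (F′, F″∘σ), in all directions u with ⟨u, n⟩ > 0;
- (F″, F), in all directions u with ⟨u, n⟩ > 0.

Singularity does not depend on the orientation of a line. So a singular line L for F that is transverse to A is singular for F′, and then for F″∘σ. That is, σL is singular for F″, and hence for F. This proves (∗).

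**Step 4: contradiction.** Fix a wall A₁, and let m₁ be the mirror of its reflection. For suitable R and ε, the flat F′ belonging to A₁ shows that every line in A₁ is (R, ε)-singular for F.

Let 𝒲 be the set of hyperplanes all of whose lines are (R, ε)-singular for F. It is closed and contains A₁. Let W be the group generated by the reflections of Step 3. By (∗) and closedness:

(∗∗) If σ is a generator and B ∈ 𝒲 is not parallel to its mirror, then σB ∈ 𝒲.

*Claim: for every g ∈ W, some member of 𝒲 is parallel to gm₁ and within distance d(A₁, m₁) of it.*

First suppose that W contains no nontrivial translation. Then parallel mirrors of reflections in W coincide. We induct on the word length of g. If the mirror of a generator σ is not parallel to gm₁, apply (∗∗). Otherwise σgm₁ = gm₁, and there is nothing to prove.

Now suppose that W contains a translation τ by a vector t ≠ 0. Write τ as a word in the generators. By (∗∗), τ^{±1}B ∈ 𝒲 for every B ∈ 𝒲 whose normal avoids a certain finite set.

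Fix any normal ν. For every generator σ whose normal avoids a nowhere dense set depending on ν, the translations στ^{±1}σ therefore preserve the set of members of 𝒲 with normal ν. By Step 2, their translation vectors are dense in the sphere of radius |t|. As k ≥ 2, they generate a dense subgroup of ℝᵏ. So 𝒲 is invariant under all translations, and then under W by (∗∗). This proves the claim.

Next we show that the closure G of W in Isom(ℝᵏ) contains the full rotation group about some point. By Step 2, the linear part of W is dense in O(k). A discrete reflection group has only finitely many mirror directions [Bo, V.3.6], so the Lie algebra 𝔤 of G is nonzero. Both ℝᵏ and 𝔰𝔬(k) are irreducible under O(k). This leaves two cases.

- The algebra 𝔤 contains all translations. Then G = Isom(ℝᵏ).
- The algebra 𝔤 projects isomorphically onto 𝔰𝔬(k). Then the identity component of G fixes a point: it is a one-parameter rotation group if k = 2, and it is compact if k ≥ 3. So it is the rotation group about that point.

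Thus the hyperplanes gm₁, g ∈ W, accumulate at hyperplanes of every direction. By the claim and closedness, 𝒲 contains hyperplanes of every direction. In particular, some line L parallel to e is singular for F. This is impossible, since P(F(L)) = F. ∎

## 6. Without robust branching, X is Euclidean

Following [LN], a point x is *(j, δ)-strained* if there are directions vᵢ, v̄ᵢ ∈ Σ_x, 1 ≤ i ≤ j, such that:

- ∠(vᵢ, w) + ∠(w, v̄ᵢ) < π + δ for all w ∈ Σ_x;
- any two of these directions with different indices make an angle less than π/2 + δ.

Let M be the open set of points having a neighbourhood homeomorphic to ℝᴺ, and let S = X ∖ M. We use three results of Lytchak and Nagano [LN, Theorems 1.1, 1.2 and 1.6, and §11].

**(L2)** M is nonempty. The dimension of T_x equals that of all small balls around x.

**(L3)** There is δ₀ > 0 such that every (N, δ₀)-strained point lies in M.

**(L4)** The points x for which T_x has no factor ℝ^{N−1} form a set of Hausdorff dimension at most N − 2.

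Below, "degree" means the mod 2 degree of a proper map between N-manifolds. Note that N ≥ k ≥ 2.

**Lemma 6.1.** *M is dense, and U ∩ M is connected for every connected open set U ⊂ X.*

*Proof.* It suffices to show that every component O of U ∩ M is dense in U. Suppose not, and let T be the set of boundary points of the closure Ō that lie in U. Then T is nonempty and disjoint from M.

Let j ≥ 0 be maximal such that T contains a (j, δ)-strained point for every δ > 0. By (L3), j < N.

Take δ small and a (j, δ)-strained point x ∈ T. Choose points pᵢ, p̄ᵢ in the directions vᵢ, v̄ᵢ. By upper semicontinuity of angles, the directions to these points satisfy the same inequalities throughout a ball B(x, 2r) ⊂ U.

Along a geodesic in this ball, the angles of the forward direction with pᵢ and p̄ᵢ are nondecreasing, by convexity. Their sum lies in (π − δ, π + δ). So each varies by less than 2δ.

Put Φ = (d(pᵢ, ·))_{i≤j}. Since x ∈ Ō and j < N, there are distinct points y₁, y₂ within δr/10 of x with Φ(y₁) = Φ(y₂). Extend [y₁, y₂] to a segment [y₁, z] of length r. Along it, the angles with the pᵢ stay within 2δ of π/2. Hence |Φᵢ(z) − Φᵢ(y₁)| ≤ 2δr.

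The point x lies in the closure of both O and U ∖ Ō, and z lies in the closure of at least one of them. So we can choose y within δr/10 of x and z′ within δr/10 of z, with one in O and the other outside Ō. By Proposition 5.2 we can also arrange that [y, z′] has no branch point.

This segment has an interior point x′ ∈ T, and |Φᵢ(z′) − Φᵢ(y)| ≤ 3δ d(y, z′). Therefore its two directions at x′ make angles less than π/2 + 7δ with all pᵢ and p̄ᵢ. Their excess is zero, so x′ is (j + 1, 7δ)-strained. As δ was arbitrarily small, this contradicts the choice of j. ∎

**Lemma 6.2.** *S has Hausdorff dimension at most N − 2.*

*Proof.* By (L4), it suffices to show that x ∈ M whenever T_x = ℝ^{N−1} × C. By (L1), (L2) and Lemma 6.1, C is a union of m ≥ 2 rays. If m = 2, then x ∈ M by (L3). Suppose m ≥ 3.

Let a₁ and a₂ be the points at distance r from the vertex on the first two rays. Let B be the ball of radius εr about a₁ in T_x. For small ε and r we have log_x⁻¹(B) ⊂ M.

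To see this, lift to X the 2N points at distance r/2 from a₁ along orthogonal axes. Represent each direction at a point of log_x⁻¹(B) by a segment of length r/2. By (L1), the relevant comparison angles are close to the Euclidean ones, and they bound the true angles from above. So these points are (N, δ₀)-strained.

Let Δ ⊂ T_x be the closed ball of radius 3r about the vertex in the copy of ℝᴺ formed by the first and third rays. Triangulate Δ finely, lift the vertices by log_x, and extend by geodesic coning. For small r this gives a continuous map g: Δ → X such that log_x∘g is within εr of the inclusion.

The degree of g is defined over the manifold M ∩ B(x, 2r), which is connected by Lemma 6.1. It is zero, because g misses the points whose logarithm is near a₂. So log_x∘g has degree zero over B. But the geodesic homotopy to the inclusion shows that this degree is one. ∎

**Lemma 6.3.** *Let φ = φ_s^ξ, let U ⊂ X be open and connected, and let Ω be open and closed in φ⁻¹(U). If Ω contains φ⁻¹(U₀) for some nonempty open U₀ ⊂ U, then φ(Ω) = U.*

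*Proof.* The set φ(S) is closed and has dimension at most N − 2. Such a set cannot separate a connected N-manifold [HW]. Hence U′ = (U ∩ M) ∖ φ(S) is a connected manifold, and it is dense in U. The map Ω ∩ φ⁻¹(U′) → U′ is a proper map of N-manifolds.

The union of the sets φ_t(S), 0 ≤ t ≤ s, is closed. It is a Lipschitz image of S × [0, s], so it has dimension at most N − 1. Choose an open cell in U₀ ∩ M that avoids it. Over this cell, the homotopy φ_t is a proper bordism between the identity and φ.

So the degree is one, and φ(Ω) ⊃ U′. Since φ(Ω) is closed in U, it equals U. ∎

Now fix F ∈ 𝓕 with F(ℝ₊e) universal. Put c(t) = F(te) and p = c(0).

**Lemma 6.4.** *The Tits angle is continuous on a neighbourhood of (c(∞), c(−∞)) in ∂X × ∂X.*

*Proof.* There are open neighbourhoods U^± of c(±∞) in X ∪ ∂X such that

no k-flat H whose closure meets both U⁺ and U⁻ has d(p, H) ∈ [1/2, 1].  (6)

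Otherwise a limit flat would miss p and have both endpoints of c in its boundary. It would then lie in P(c) = F, which is absurd.

Choose a point x₀ on c such that the ray from x₀ to c(−∞) lies in U⁻. Choose a small ball B₀ about x₀ with closure in U⁻. Finally, choose open neighbourhoods V^± ⊂ U^± ∩ ∂X of c(±∞) such that:

- every ray from B₀ to V⁺ passes within 1/4 of p;
- every ray from x₀ to V⁻ lies in U⁻.

Let ξ ∈ V⁺ be regular, let η ∈ V⁻, and let x ∈ [x₀, η). Let U be a bounded connected open set that contains B₀ ∪ [x₀, x] and has closure in U⁻.

The lines c′ with c′(∞) = ξ and c′(0) ∈ Ū form a compact set. The flat P(c′) depends continuously on c′, because it is the unique k-flat containing c′. By (6), this set of lines is the disjoint union of the compact sets

𝓛₀ = {d(p, P(c′)) < 1/2} and 𝓛₁ = {d(p, P(c′)) > 1}.

The point c′(−s) determines c′ on [−s, ∞). So by compactness, the images of 𝓛₀ and 𝓛₁ under c′ ↦ c′(−s) are disjoint for large s. Together they cover φ_s⁻¹(U). Let Ω be the part of φ_s⁻¹(U) covered by the image of 𝓛₀. It is open and closed in φ_s⁻¹(U), and it contains φ_s⁻¹(B₀).

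By Lemma 6.3, x ∈ φ_s(Ω). So some k-flat within distance 1 of p contains x and has ξ in its boundary.

Now let x → η, and use that regular points are dense by minimality. We find that every pair in V⁺ × V⁻ lies in the boundary of a k-flat within distance 1 of p. These flats form a compact family, and ∠(H[u], H[v]) = ∠(u, v) in every flat H. Continuity follows. ∎

**Proposition 6.5.** *X is Euclidean.*

*Proof.* Let ξ = F[e] and q = q_ξ, with q∘F = id. Let H be any k-flat with ξ ∈ ∂H, parametrized so that q∘H = id. Then d(H(y + te), F(y + te)) → 0 for every y. By (2), there are γₙ, tₙ and ρ with ρe = e such that

γₙF(tₙe + ·) → F∘ρ and γₙH(tₙe + ·) → F∘ρ.

By Lemma 6.4, there is θ₀ > 0, independent of H, such that whenever θ = ∠(u, e) < θ₀,

∠(H[u], F[−e]) = ∠(F[ρu], F[−e]) = π − θ.

We also have ∠(H[u], F[e]) = θ. By (C2), the convex function b_{H[u]}∘c has the same slope at both ends, so it is affine. By (C3), H[u] ∈ ∂P(c) = ∂F. Applying q gives H[u] = F[u]. Thus **every k-flat with ξ in its boundary has the cap K = {F[u] : ∠(u, e) < θ₀} in its boundary**.

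We finish with a maximal angle argument, as in [B95, Chapter IV]. Call (a, b) ∈ ∂X × ∂X a *flat pair* if every point of X lies in a k-flat with a and b in its boundary. Flat pairs form a nonempty compact Γ-invariant set, and the Tits angle is continuous on it. Let δ be its maximum.

The points belonging to a flat pair of angle δ form a nonempty closed invariant set. By minimality there is such a pair (ξ, b). Then (a, b) is a flat pair for every a ∈ K.

If δ < π, some a ∈ K has ∠(a, b) > δ, because K is a neighbourhood of ξ in a round sphere containing b. Hence δ = π. Every point of X therefore lies on a line from b to ξ. So X is the parallel set of a line ending at the regular point ξ, and X ≅ ℝᵏ. ∎

This completes the proof of Theorem A.

## 7. Proofs of Theorem B and Corollary C

Call a subset of ∂X *symmetric* if, with each of its points ξ, it contains every η with ∠(ξ, η) = π. We use the following theorem.

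**Theorem (Stadler [S3]).** *Let X be as in §1. If ∂X contains a nonempty proper closed symmetric subset, then X is a Riemannian symmetric space, a Euclidean building or a nontrivial metric product.*

*Proof of Theorem B.* Suppose Γ contains no rank one isometry. By duality and [B95, Lemmas III.3.1 and III.3.2], every line bounds a flat half-plane. So the Tits diameter of ∂X is π [BH, II.9.21], and ∂X is connected.

If Γ acts minimally on ∂X, then X is Euclidean by Theorem A. Its dimension is at least 2, so it is a product.

Suppose the action is not minimal. Let O(ξ) be the orbit closure of ξ, and let D(ξ) be the set of points dual to ξ. The set D(ξ) is nonempty, closed and invariant. Under the duality condition every O(ξ) is minimal [B95, Proposition III.1.9]. Since the set of dual pairs is closed and invariant, D(ξ) depends only on O(ξ).

We claim that D(ξ) = O(η) whenever ∠(ξ, η) = π. This is an instance of π-convergence [PS]. Let γₙ⁻¹o → ξ and γₙo → ζ, and pass to a subsequence with γₙη → η′. For all x, y ∈ X,

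∠_y(γₙ⁻¹x, η) + ∠_x(γₙy, γₙη) ≤ π.

Taking limits and then suprema gives ∠(ξ, η) + ∠(ζ, η′) ≤ π. So ζ = η′ ∈ O(η). Thus D(ξ) ⊂ O(η), and minimality gives equality.

It follows that O(ξ) ∪ D(ξ) is closed and symmetric. It is a union of at most two minimal sets, each different from ∂X. As ∂X is connected, the union is a proper subset. Stadler's theorem applies, and the rank is at least 2 because every line bounds a flat half-plane. ∎

*Proof of Corollary C.* By Theorem B, Γ contains a rank one isometry. Since X is not a line, ∂X has more than two points. So Γ contains a nonabelian free group [B95, Theorem III.3.5]. The action is thus proper and nonelementary, with a rank one element. For such actions, acylindrical hyperbolicity is due to Sisto [Si], and the description of the Poisson boundary is [CFFT, Corollary 1.3(5)]. ∎
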